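\documentclass{amsart}

\numberwithin{equation}{section}

\usepackage{amssymb}
\usepackage{enumerate}
\usepackage{dsfont}
\usepackage[colorlinks]{hyperref}

\newtheorem{thmm}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}

\newcommand\cA{{\mathcal A}}
\newcommand\cC{{\mathcal C}}
\newcommand\cD{{\mathcal D}}
\newcommand\cE{{\mathcal E}}
\newcommand\cO{{\mathcal O}}
\newcommand\cR{{\mathcal R}}
\newcommand\bE{{\mathbb E}}
\newcommand\bP{{\mathbb P}}
\newcommand\bR{{\mathbb R}}
\newcommand\bT{{\mathbb T}}
\newcommand\bZ{{\mathbb Z}}
\newcommand\ve{\varepsilon}
\newcommand\vf{\varphi}
\newcommand\Id{{\mathds{1}}}
\newcommand\bn{{\mathbf n}}
\newcommand\mk{{\mathsf m}}
\newcommand\dist{\operatorname{dist}}
\newcommand\Ar{\operatorname{Ar}}

\begin{document}

\title[Rarely colliding hard discs]{Rarely colliding hard discs: a derivation of the Gaspard--Gilbert master equation}
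\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
I study finitely many hard discs, each caged in a dispersing cell and able to touch its neighbours only near the corners. I prove that, as the collisions between the discs become rare, their energies converge to the Markov jump process predicted by Gaspard and Gilbert. The same holds for small discs sharing a Sinai billiard, where the limit is a process of Kac type. For the interacting system the proof uses only convexity and the invariance of the volume.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}
Liverani's paper \cite{Li} on multidimensional expanding maps with singularities was conceived as a preparation for billiards, with limit laws among the declared goals. For one particle in a planar dispersing table, the transfer operator programme described there has since been realized, both for the map \cite{DZ} and for the flow \cite{BDL}; see \cite{DeL} for a survey. Yet the limit laws that statistical mechanics asks for concern interacting particles. These form high dimensional semi-dispersing billiards, which are not uniformly hyperbolic and for which I know of no spectral gap.

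The test case is heat conduction. Bunimovich, Liverani, Pellegrinotti and Suhov \cite{BLPS} introduced systems of hard discs caged by fixed scatterers. Each disc stays in its cell but can hit its neighbours, so energy is transported while mass is not. Gaspard and Gilbert \cite{GG1,GG2} proposed to derive Fourier's law for such systems in two steps. First, when the collisions between discs are rare, the energies should follow an explicit Markov jump process. Second, the hydrodynamic limit of this process should be a heat equation. The jump process has been studied in \cite{GKS,Sa}. The first step, which is the one that involves Newton's equations, has to my knowledge remained open.

The closest results I know are the following. Dolgopyat and Liverani \cite{DoL} obtained a limiting diffusion for the energies of weakly coupled geodesic flows, where the interaction is smooth. Keller and Liverani \cite{KL} treated expanding maps coupled by collisions, a model with no conserved quantity. B\'alint, Gilbert, N\'andori, Sz\'asz and T\'oth \cite{BGNST} proposed a lower dimensional variant of the problem, identified the expected limit and tested it numerically; the equidistribution theorem of \cite{BNST} was proved as a step towards it. Dolgopyat and N\'andori \cite{DN} found the limit law of the \emph{first} collision between two small discs in a Sinai billiard.

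Here I carry out the first step for any finite number of caged discs and any absolutely continuous initial law. The same argument describes all the successive collisions between small discs in a Sinai billiard.

The point of departure is the comparison, made in \cite[Section 4]{Li}, between the true dynamics and the orbits that keep away from the singularities. Since the volume is invariant, most orbits stay at a polynomial distance from the singularities for a polynomial time. Along them each collision obeys polynomial bounds, and convexity prevents these bounds from being compounded. This is enough to show that past and future are nearly independent once the present is known with a suitable precision. The precision is very high, but the uncoupled dynamics wipes it out long before the next collision. In particular, no growth lemma, homogeneity strip or mixing estimate is needed for the interacting system.\footnote{ Several tools are borrowed: convex wave fronts \cite{SC}, Hopf's argument, the identity between temporal distance and symplectic area \cite{KB}, and the use of entropy to select a good scale, in the spirit of \cite{HS}. The known results that I use for a single particle are listed in Appendix \ref{sec:planar}.}

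I do not address the second step. The number of discs is fixed, and I obtain no rate of convergence.

\section{The class of billiards}
Consider $N\geq 2$ discs of unit mass and diameter $\sigma$. The centre $q_i$ of the $i$-th disc moves with velocity $v_i$ in a table $D_i$ and is reflected specularly at $\partial D_i$. When $|q_i-q_j|=\sigma$ the two discs exchange the components of their velocities along $q_i-q_j$. I call this a \emph{binary collision}. A \emph{scatterer} is a compact convex set whose boundary, a \emph{wall}, is $\cC^\infty$ with positive curvature. The diameter depends on a small parameter $\ve$, while the tables do not.

I will assume either conditions {\bf 1-3} (\emph{caged discs}) or condition {\bf 4} (\emph{small discs}).
\begin{enumerate}[\bf 1.]
\item Each $D_i$ is the closure of a bounded connected component of the complement of finitely many scatterers in $\bR^2$. No point of $D_i$ lies on more than two walls. Two walls meeting at a point of $D_i$, a \emph{corner}, do so transversally.
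\item $\sigma=\sigma_0+\ve$, where $\sigma_0=\min_{i\neq j}\dist(D_i,D_j)>0$. Write $i\sim j$ if $\dist(D_i,D_j)=\sigma_0$. In this case the distance is attained at only one pair of points $c_{ij}\in D_i$, $c_{ji}\in D_j$, and these are corners.
\item If $i\sim j$, the vector $c_{ij}-c_{ji}$ points into the wedge formed by $D_i$ at $c_{ij}$, and makes angles $\alpha^\pm_{ij}\in(0,\pi/2)$ with its two sides.
\item All the $D_i$ equal one table $D$ with finite horizon, obtained by removing from $\bT^2$ the interiors of finitely many disjoint scatterers. Moreover $\sigma=\ve$, and $i\sim j$ for all $i\neq j$.
\end{enumerate}
\begin{rem}
Keeping the tables fixed amounts to shrinking the physical obstacles by as much as the radius of the discs grows. Condition {\bf 3} forces two touching discs to be at distance $\cO(\ve)$ from their corners. It also prevents a wall from throwing a disc straight back at its partner.
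\end{rem}

Let $x=(q,v)$ be the state of the system and $\Phi^t$ the flow. It is defined almost everywhere and preserves the Lebesgue measure. Let $E=(E_1,\dots,E_N)$, $E_i=|v_i|^2/2$, be the vector of the energies. Set
\[
\begin{aligned}
&\gamma=3,\quad \kappa_{ij}=\frac{(\tan\alpha^+_{ij}+\tan\alpha^-_{ij})(\tan\alpha^+_{ji}+\tan\alpha^-_{ji})}{6\,|D_i|\,|D_j|}&&\text{for caged discs,}\\
&\gamma=1,\quad \kappa_{ij}=\frac{2\pi}{|D|}&&\text{for small discs.}
\end{aligned}
\]
The Gaspard--Gilbert process is the Markov jump process with generator
\[
\cA\psi(E)=\sum_{\substack{i<j\\ i\sim j}}\frac{\kappa_{ij}}{4\pi^2}\int_{[0,2\pi]^2}\!\Big(\sqrt{2E_i}\cos\theta_i-\sqrt{2E_j}\cos\theta_j\Big)_+\big[\psi(E')-\psi(E)\big]\,d\theta_i\,d\theta_j ,
\]
where $E'_k=E_k$ for $k\neq i,j$ and
\[
E_i'=E_i\sin^2\theta_i+E_j\cos^2\theta_j,\qquad E_j'=E_j\sin^2\theta_j+E_i\cos^2\theta_i .
\]
The total energy is conserved, and the rates are bounded once it is fixed.

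\begin{thmm}\label{thm:main}
Assume {\bf 1-3}, or {\bf 4}. Let $\rho$ be a probability density on $\prod_iD_i\times\bR^{2N}$, and distribute $x$ according to $\rho$, conditioned on the absence of overlaps. Then, as $\ve\to0$, the process
\[
t\mapsto E(\Phi^{\ve^{-\gamma}t}x),\qquad t\geq 0,
\]
converges weakly, in the Skorokhod topology, to the Markov process with generator $\cA$ started from the law of $E$ under $\rho$.
\end{thmm}

\begin{rem}
The total energy can be fixed. If the initial law has a density on an energy shell, multiply $v$ by an independent positive factor having a density, and apply the Theorem. The original process is a continuous function of the new one, since the factor can be read off from the total energy. On the contrary, my argument does not cover initial laws in which each $E_i$ is prescribed.
\end{rem}
\begin{rem}
For small discs the limit is Kac's process \cite{Kac} for hard discs, with the directions of the velocities resampled before each collision.
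\end{rem}

\subsection{An example}
Here is the model of Gaspard and Gilbert on the square lattice. Let $R\in(1/2,1/\sqrt2)$ and place fixed discs of radius $R-\sigma/2$ at the points of $\bZ^2+(\frac12,\frac12)$. Put a moving disc around each site $i$ of a finite connected subset of $\bZ^2$. Its centre is confined to $D_i=i+D$, where $D$ is bounded by four circular arcs of radius $R$. Conditions {\bf 1-3} hold, the neighbours are those of the lattice, and
\[
\sigma_0=\sqrt{4R^2-1},\qquad \tan\alpha^\pm_{ij}=\sigma_0,\qquad \kappa_{ij}=\frac{2\sigma_0^2}{3|D|^2}.
\]

\begin{proof}[{\bf Proof of Theorem \ref{thm:main}}]
By approximation in $L^1$ it suffices to treat a Lipschitz density $\rho$ with compact support. Rescaling velocities and time, I may take the support in $M_0=\prod_iD_i\times\{|v|<1\}$. Let $M\subset M_0$ be the set of states without overlaps, and let $\mu_0,\mu$ be the normalized Lebesgue measures on $M_0,M$. Then $\mu_0(M)\to1$ and the initial law is at most $C\mu$.\footnote{ The letters $C,c$ denote positive constants independent of $\ve$, whose value may change from line to line. A subscript indicates an additional dependence. The symbol $o(1)$ always refers to $\ve\to0$, with the other parameters fixed.} Let $\Phi_0^t$ be the \emph{uncoupled flow} on $M_0$, in which the discs ignore each other.

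\smallskip\noindent\emph{The collision rate.}
Suppose that two caged discs satisfy $|q_i-q_j|\leq\sigma+2\ve$. By {\bf 2} and {\bf 3} we have $i\sim j$, and the discs are within $C_1\ve$ of $c_{ij}$ and $c_{ji}$, for some constant $C_1$. Let $s_i,s_j$ be their depths, measured from the corners along the line that joins them. Then $|q_i-q_j|=\sigma_0+s_i+s_j+\cO(\ve^2)$, and the width of $D_i$ at depth $s$ is $(\tan\alpha^+_{ij}+\tan\alpha^-_{ij})s+\cO(s^2)$. Since $\int_0^\ve s(\ve-s)\,ds=\ve^3/6$, we get
\[
\frac1{|D_i||D_j|}\int_{D_i\times D_j}\boldsymbol\delta(|q_i-q_j|-\sigma)\,dq_i\,dq_j=\kappa_{ij}\ve^\gamma(1+o(1)).
\]
For small discs the same formula is immediate.

Under $\mu$, the mean number of binary collisions per unit time is described by the flux measure $\nu$. For the pair $i,j$ it is
\[
d\nu=|M|^{-1}\boldsymbol\delta(|q_i-q_j|-\sigma)\,\big\langle v_i-v_j,\tfrac{q_j-q_i}{\sigma}\big\rangle_+\,dq\,dv .
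\]
Call $E,E'$ the energies before and after the collision. By rotation invariance the integral over the velocities does not depend on $q$. Hence, for bounded $\chi$ and $\psi$,
\begin{equation}\label{eq:flux}
\begin{split}
&\ve^{-\gamma}\!\int\chi(E)[\psi(E')-\psi(E)]\,d\nu=\int\chi(E)\,\cA\psi(E)\,d\mu+o(1)\|\chi\|_\infty\|\psi\|_\infty,\\
&\ve^{-\gamma}\!\int|\chi(E)|\,d\nu\leq C\int|\chi(E)|\,d\mu .
\end{split}
\end{equation}
In particular, a time interval of length $t$ contains a binary collision with probability at most $C\ve^\gamma t$.

Let $\tau$ be the time from a binary collision to the next one. By Lemma \ref{lem:cluster},
\[
\omega(\Delta):=\limsup_{\ve\to0}\ve^{-\gamma}\nu(\tau\leq\Delta\ve^{-\gamma})\longrightarrow0\qquad\text{as }\Delta\to0 .
\]
Consider the rescaled process on a bounded interval. It has two jumps less than $\Delta$ apart with probability at most $C\omega(\Delta)+o(1)$, and a jump in a given window of length $\Delta$ with probability at most $C\Delta$. The paths are piecewise constant with values in a compact set. So their laws are tight, and the limit points have no fixed time of discontinuity.

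\smallskip\noindent\emph{The conditional drift.}
Set
\begin{equation}\label{eq:param}
h=\lceil\ve^{-10}\rceil^{-1},\qquad t_*=\lceil\ve^{-4}\rceil,\qquad \Lambda=\ln\ve^{-1}.
\end{equation}
In the rest of this proof I round the times to multiples of $h$. This changes the energies only with probability $o(1)$. A \emph{future observable} is a function $Y(\Phi^{t_1}x,\dots,\Phi^{t_p}x)$, where $Y$ is bounded, Lipschitz and independent of $\ve$, and the $t_l\in h\bZ\cap[0,t_*]$ may depend on $\ve$. \emph{Past observables} are defined in the same way, with $t_l\in h\bZ\cap[-t_*,0]$.

Fix a Lipschitz function $\psi$ and $\Delta\in(0,1)$. Let $t=\Delta\ve^{-\gamma}$ and
\[
g=\psi(E\circ\Phi^t)-\psi(E),\qquad g_0=\Delta\,\cA\psi(E).
\]
I claim that, for every past observable $f$,
\begin{equation}\label{eq:key}
\limsup_{\ve\to0}\left|\int f\,(g-g_0)\,d\mu\right|\leq C_\psi\|f\|_\infty\,\Delta\sqrt{\omega(\Delta)} .
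\end{equation}

Let us first compute $\bar g=\mu(g\,|\,E)$. The points having a binary collision in $[0,t]$ form a flow box over the first such collision. Its height is $\min\{t,\tau^-\}$, where $\tau^-$ is the time elapsed since the previous binary collision. By time reversal $\tau^-$ and $\tau$ have the same distribution under $\nu$. The points with two or more binary collisions in $[0,t]$ have measure at most $t\,\nu(\tau\leq t)$. Therefore
\[
\begin{split}
&\left|\int\chi(E)g\,d\mu-t\int\chi(E)[\psi(E')-\psi(E)]\,d\nu\right|\leq C_\psi\|\chi\|_\infty\, t\,\nu(\tau\leq t),\\
&\left|\int\chi(E)g\,d\mu\right|\leq C_\psi\, t\int|\chi(E)|\,d\nu .
\end{split}
\]
By \eqref{eq:flux}, $\|\bar g-g_0\|_{L^1}\leq C_\psi\Delta\,\omega(\Delta)+o(1)$ and $\|\bar g-g_0\|_{L^\infty}\leq C_\psi\Delta$. Thus
\begin{equation}\label{eq:gbar}
\|\bar g-g_0\|_{L^2}\leq C_\psi\Delta\sqrt{\omega(\Delta)}+o(1).
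\end{equation}

Next, apply Lemma \ref{lem:indep} to the future observable $g$. It provides a partition $\cD$ into cubes of side $\delta\in[e^{-C\Lambda^3},h]$ such that $u=\mu(g\,|\,\cD)$ satisfies
\begin{equation}\label{eq:markov}
\int f\,(g-u)\,d\mu=o(1).
\end{equation}
This holds for every past observable $f$, and also for $f=u\circ\Phi^{-L}$ with $L=\ve^{-1/2}$. Since $\ve^\gamma L\to0$, we have $g\circ\Phi^L=g$ outside a set of measure $o(1)$. Hence
\[
\begin{split}
\int u\circ\Phi^{-L}\cdot u\,d\mu&=\int u\circ\Phi^{-L}\cdot g\,d\mu+o(1)=\int u\cdot g\circ\Phi^{L}\,d\mu+o(1)\\
&=\int ug\,d\mu+o(1)=\int u^2\,d\mu+o(1).
\end{split}
\]
In other words $\|u\circ\Phi^L-u\|_{L^2(\mu)}\to0$. Extend $u$ to $M_0$, keeping it constant on the cubes.\footnote{ On the cubes that miss $M$, set $u=0$.} The maps $\Phi^L$ and $\Phi_0^L$ agree outside a set of measure $o(1)$, and $L/\ln\delta^{-1}\to\infty$. So Lemma \ref{lem:hopf} applies: there is a function $\bar u$ of the energies with $\|u-\bar u\|_{L^2}\to0$. Since $g_0$ is continuous, its oscillation on the cubes is $o(1)$. Accordingly,
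\[
\begin{split}
\|u-g_0\|_{L^2}^2&=\int(u-g_0)(g-g_0)\,d\mu+o(1)=\int(\bar u-g_0)(\bar g-g_0)\,d\mu+o(1)\\
&\leq\|u-g_0\|_{L^2}\|\bar g-g_0\|_{L^2}+o(1).
\end{split}
\]
Together with \eqref{eq:gbar} and \eqref{eq:markov}, this proves \eqref{eq:key}.

\smallskip\noindent\emph{The limit.}
Let $E(\cdot)$ be a limit point of the rescaled processes. Take $s<s'$ and a bounded Lipschitz function $Y$ of the values of the path at finitely many times in $[0,s]$. Seen from any time in $[s\ve^{-\gamma},s'\ve^{-\gamma}]$, the product $\rho\,Y$ is a past observable. Divide $[s,s']$ into intervals of length $\Delta$ and apply \eqref{eq:key} to each of them, using the invariance of $\mu$. The total error is at most $C_{\psi,\rho,Y}(s'-s)\sqrt{\omega(\Delta)}$. Letting $\ve\to0$ and then $\Delta\to0$ gives
\[
\bE\left[Y\cdot\Big(\psi(E(s'))-\psi(E(s))-\int_s^{s'}\cA\psi(E(r))\,dr\Big)\right]=0 .
\]
So $E(\cdot)$ solves the martingale problem for $\cA$, with the stated initial law. As $\cA$ is a bounded operator on the continuous functions on $\{E_i\geq 0,\ \sum_iE_i\leq\frac12\}$, the solution is unique \cite[Chapter 4]{EK}.
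\end{proof}

\section{Local independence of past and future}\label{sec:indep}
Recall the parameters \eqref{eq:param}.
\begin{lem}\label{lem:indep}
Let $g$ be a future observable. For each small $\ve$ there exists $\delta\in[e^{-C\Lambda^3},h]$ with the following property. Let $\cD$ be the standard partition of the phase space into cubes of side $\delta$, and $u=\mu(g\,|\,\cD)$. Then
\[
\int f\,(g-u)\,d\mu=o(1)
\]
if $f$ is a past observable, or if $f=u\circ\Phi^{-t}$ with $t\in h\bZ\cap[0,t_*]$.
\end{lem}
The idea is to move a point at random in two independent ways, one preserving its past and the other its future. I begin by constructing these moves.

\subsection{Wave fronts}
Let $n=2N$. Our system is a billiard in a union of components of $\{q\in\bR^n: d_k(q)\geq0\ \forall k\}$.\footnote{ For small discs, replace $\bR^n$ by $\bT^n$. All the constructions below are local.} The $d_k$ are the signed Euclidean distances from finitely many convex cylinders: one for each disc and each wall of its table, and one for each pair $i\sim j$. Where $|d_k|\leq10h$, the derivatives of $d_k$ of order $l$ are $\cO(\ve^{1-l})$.

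A free flight of duration $s$ acts on tangent vectors by $(dq,dv)\mapsto(dq+s\,dv,dv)$. Consider a collision with the $k$-th cylinder, with unit normal $\bn$ and outgoing velocity $v$. Differentiating the law of reflection, one finds that it acts by
\[
(dq,dv)\mapsto(O\,dq,\;O\,dv+\Theta O\,dq),\qquad \Theta=2\langle v,\bn\rangle\,V^*(D^2d_k)V\geq0,
\]
where $O=1-2\bn\bn^*$ and $V=1-\langle v,\bn\rangle^{-1}v\,\bn^*$. Hence a subspace $\{dv=B\,dq\}$, with $B$ symmetric and positive definite, is sent to a subspace of the same kind, according to
\begin{equation}\label{eq:front}
\begin{aligned}
&B\mapsto(B^{-1}+s)^{-1},&&dq\mapsto(1+sB)\,dq&&\text{(flight)},\\
&B\mapsto OBO^*+\Theta,&&dq\mapsto O\,dq&&\text{(collision)}.
\end{aligned}
\end{equation}
Two features are essential. The length $|dq|$ never decreases. Also, both maps of $B$ are $1$-Lipschitz in the operator norm. For the first one this follows from
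\[
(B^{-1}+s)^{-1}-(\tilde B^{-1}+s)^{-1}=(1+sB)^{-1}(B-\tilde B)(1+s\tilde B)^{-1}.
\]

Let $x$ be a point near which $\Phi^{-t_*}$ is smooth, and put $p^-(x)=v'-q'$, where $(q',v')=\Phi^{-t_*}x$. The level sets of $p^-$ are the images of planes of slope $B=1$. So
\[
dp^-=P^-\,(dv-B^-dq),
\]
with $B^-(x)$ positive definite and $P^-(x)$ invertible. Let $J^-=|\det P^-|$. As the flow preserves the volume, $J^-$ is the Jacobian of $q'\mapsto q$ along the level set. That is, it is the product of the factors $\det(1+sB)$ arising in \eqref{eq:front}. Define $p^+,B^+,J^+$ by composing $p^-,B^-,J^-$ with $(q,v)\mapsto(q,-v)$. The level sets of $p^+$ have slope $-B^+$.

Call $(q,v)\in M$ \emph{regular} if $d_k(q)>h^2$ for all $k$ and, whenever $d_k(q)\leq3h$,
\[
|\langle v,\nabla d_k(q)\rangle|>h^{1/2}\qquad\text{and}\qquad d_l(q)>3h\ \text{ for all }l\neq k .
\]
The set $\{d_k\leq3h,\ d_l\leq3h\}$ has measure $\cO(h^2)$. This follows from transversality if $k,l$ are two walls for the same disc, and from Fubini's Theorem otherwise. Thus the irregular points have measure $\cO(h^{3/2})$. Let $G$ be the open set of the points $z$ such that $\Phi^tz$ is regular for all $t\in h\bZ\cap[-t_*,t_*]$. By the invariance of $\mu$,
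\[
\mu(M\setminus G)\leq Ct_*h^{1/2}\leq C\ve .
\]

\begin{lem}\label{lem:slide}
There exists an integer $A\geq10$ such that the following holds for small $\ve$. For $z=(q,v)\in G$ and $|\xi|<h^A$ there are points $W^\pm(z,\xi)\in\{q+\xi\}\times\bR^n$, depending smoothly on $(z,\xi)$, with $W^\pm(z,0)=z$. The flow $\Phi^{\pm t_*}$ is smooth near $x=W^\pm(z,\xi)$, we have $p^\pm(x)=p^\pm(z)$, and
\begin{enumerate}[\rm (a)]
\item $|\Phi^{\pm t}x-\Phi^{\pm t}z|\leq h^{-3}|\xi|$ for all $t\in h\bZ\cap[0,t_*]$;
\item $h\leq B^\pm(x)\leq h^{-3}$;
\item $\|B^\pm(x)-B^\pm(z)\|+|\ln J^\pm(x)-\ln J^\pm(z)|\leq h^{-A}|\xi|$.
\end{enumerate}
\end{lem}
\begin{proof}
By time reversal it suffices to construct $W^-$. Suppose that $y$ and $\Phi^hy$ are regular. During the time $h$ an orbit starting near $y$ can meet only one cylinder. It can do so only once, by convexity, and with normal velocity at least $h^{1/2}/2$. If the orbit of $y$ does collide, the collision is at least $h^2$ away from both ends of the time interval. By the implicit function Theorem there is a constant $a$ such that $\Phi^h$ is smooth on the ball of radius $h^a$ around $y$. On this ball it consists of a flight of duration $s$, a collision, and a flight of duration $h-s\geq h^2/2$, and the functions $s,O,\Theta$ have $\cC^1$ norm at most $h^{-a}$. If there is no collision, take $s=0$, $O=1$, $\Theta=0$.

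Let $(q_k,v_k)=\Phi^{kh-t_*}z$, for $0\leq k\leq K=t_*/h$. Let $U_k$ be the open ball of radius $h^{a+3}$ around $q_k$. I construct by induction graphs $v=F_k(q)$ over $U_k$, passing through $(q_k,v_k)$, with
\[
(1+kh)^{-1}\leq DF_k\leq 2h^{-2}.
\]
Start from $F_0(q)=v_0+q-q_0$. The graph of $F_k$ lies in the ball on which $\Phi^h$ has just been described. Let $\pi_k(q)$ be the position of $\Phi^h(q,F_k(q))$. By \eqref{eq:front}, $\|D\pi_k^{-1}\|\leq1$. Lifting the radii of $U_{k+1}$, we obtain a smooth $1$-Lipschitz right inverse $U_{k+1}\to U_k$ of $\pi_k$, sending $q_{k+1}$ to $q_k$. Hence the image of the graph contains a graph $F_{k+1}$ over $U_{k+1}$. The lower bound for $DF_{k+1}$ holds because a collision can only increase $B$. The upper bound holds because the last flight lasts at least $h^2/2$.

Set $W^-(z,\xi)=(q+\xi,F_K(q+\xi))$. The construction depends smoothly on $z$, and $p^-$ is constant on the graph. The inverses of the $\pi_k$ are $1$-Lipschitz, so (a) and (b) follow.

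To prove (c), let $B_k,\tilde B_k$ be the slopes along the orbits of $z$ and $x$. One step of \eqref{eq:front} is $1$-Lipschitz in $B$ and $h^{-C}$-Lipschitz in $(s,O,\Theta)$. Thus, by (a),
\[
\|B_{k+1}-\tilde B_{k+1}\|\leq\|B_k-\tilde B_k\|+h^{-C}|\xi| .
\]
Since $K\leq h^{-2}$, all these differences are at most $h^{-C}|\xi|$. Finally, $\ln J^-$ is a sum of at most $2K$ terms $\ln\det(1+sB)$. Each of them changes by at most $h^{-C}|\xi|$ when $z$ is replaced by $x$. It remains to choose $A$ large.
\end{proof}

\subsection{Choice of the scale}
The slopes $B^\pm$ depend on the remote past and future, and I have no control on how they vary from one front to a nearby one. I will only use that $B^+$ carries little entropy.

\begin{proof}[{\bf Proof of Lemma \ref{lem:indep}}]
Define the \emph{mark} of $y\in M$ as $\mk(y)=(\hat B(y),\hat g(y))$. Here $\hat g$ is $g$ rounded to a multiple of $h$. The matrix $\hat B(y)$ is $B^+(y)$, with the entries rounded to multiples of $h^A$, if $h\leq B^+(y)\leq h^{-3}$; otherwise it is the identity. The mark takes at most $h^{-C}$ values, so its entropy is at most $C\Lambda$.

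Let $\cD_j$ be the nested partitions into cubes of side $\delta_j=h^{6Aj}$. The conditional entropy $H_\mu(\mk\,|\,\cD_j)$ is non-increasing in $j$. So there is $1\leq j\leq\Lambda^2$ with
\[
H_\mu(\mk\,|\,\cD_j)-H_\mu(\mk\,|\,\cD_{j+1})\leq C\Lambda^{-1}.
\]
Take $\delta=\delta_j$, $\cD=\cD_j$ and $r=h^{3A}\delta$, so that $\delta_{j+1}=h^{3A}r$. For a cube $Q$, let $\beta_Q$ be the distribution of the mark under $\mu(\cdot\,|\,Q)$. For $Q\in\cD_{j+1}$, let $\hat Q\in\cD$ be the cube containing it. Pinsker's inequality gives
\[
\sum_{Q\in\cD_{j+1}}\mu(Q)\,\|\beta_Q-\beta_{\hat Q}\|_{\ell^1}\leq C\Lambda^{-1/2}.
\]
Say that $y\in Q\in\cD_{j+1}$ is \emph{typical} if $\beta_Q(\mk(y))\leq(1+\Lambda^{-1/4})\beta_{\hat Q}(\mk(y))$. The other points have measure $\cO(\Lambda^{-1/4})$.

Now choose $z$ according to $\mu$ and, independently, $\xi^-$ and $\xi^+$ uniformly in the ball $U_r\subset\bR^n$ of radius $r$. If $z\in G$, set
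\[
x=W^-(z,\xi^-),\qquad y=W^+(z,\xi^+).
\]

The map $(z,\xi^-,\xi^+)\mapsto(x,y)$ is injective. Indeed, suppose that $z=(q,v)$ and $z'=(q',v')$ give the same $x$. Then the graphs $W^-(z,\cdot)$ and $W^-(z',\cdot)$ meet. Near any common point both coincide with a level set of $p^-$. So they agree over the intersection of their domains, which is convex and contains $q$ and $q'$. Thus $z'$ lies on the graph $W^-(z,\cdot)$. If $z$ and $z'$ also give the same $y$, then $z'$ lies on $W^+(z,\cdot)$ as well. By Lemma \ref{lem:slide}(b), $\langle v'-v,q'-q\rangle$ is then at least $h|q'-q|^2$ and at most $-h|q'-q|^2$. Hence $z=z'$. The same reasoning shows that $z\mapsto W^\pm(z,\xi)$ is injective for each fixed $\xi\in U_r$.

Let us compute the Jacobians. The map $(q,v)\mapsto(q,p^\pm)$ has Jacobian $J^\pm$. The map $(q,v)\mapsto(p^-,p^+)$ has Jacobian $J^-J^+\det(B^-+B^+)$. We have $p^-(x)=p^-(z)$ and $p^+(y)=p^+(z)$, and the positions of $x,y$ are $q+\xi^-$, $q+\xi^+$. Therefore
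\begin{equation}\label{eq:jac}
dx\,dy=\frac{J^-(z)J^+(z)}{J^-(x)J^+(y)}\,\det\big(B^-(z)+B^+(z)\big)\,dz\,d\xi^-d\xi^+ .
\end{equation}
The ratio is $1+o(1)$ by Lemma \ref{lem:slide}(c). Likewise $z\mapsto W^+(z,\xi)$ has Jacobian $J^+(z)/J^+(y)=1+o(1)$, so the law of $y$ has density at most $(1+o(1))|M|^{-1}$.

Let $\cE$ be the event that $z\in G$, that $x,y$ belong to $M$ and to the same cube of $\cD$, and that $y$ is typical. Both points are within $h^{-3}r\leq h\delta$ of $z$. By this and the last estimate, $\bP(\cE)=1-o(1)$.

For positive matrices $B,B'$ consider the linear map
\[
\mathsf L_{B,B'}(\xi^-,\xi^+)=(\xi^+-\xi^-,\,-B\xi^--B'\xi^+),\qquad|\det\mathsf L_{B,B'}|=\det(B+B').
\]
Let $k_{B,B'}$ be the uniform probability density on the image of $U_{(1+h)r}\times U_{(1+h)r}$ under this map. On $\cE$, take $B=B^-(x)$ and $B'=\hat B(y)$, and let $y'$ be any point in the cube of $\cD_{j+1}$ containing $y$. By Lemma \ref{lem:slide},
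\[
|y'-x-\mathsf L_{B,B'}(\xi^-,\xi^+)|\leq C(h^Ar+h^{-A}r^2+\delta_{j+1})\leq Ch^Ar,\qquad\|\mathsf L_{B,B'}^{-1}\|\leq Ch^{-4}.
\]
So $y'-x$ lies in the support of $k_{B,B'}$. Moreover $\det(B+B')$ equals the determinant in \eqref{eq:jac}, up to a factor $1+o(1)$. It follows that, on $\cE$, the density of the pair $(x,y)$ is at most
\[
(1+o(1))\,|M|^{-1}\inf_{y'\in Q}k_{B^-(x),\hat B(y)}(y'-x),\qquad\text{where } y\in Q\in\cD_{j+1}.
\]

Fix $x$, call $\cD(x)$ its cube, and fix a value $\mk=(B',g')$ of the mark. Integrate the last bound over the typical $y\in\cD(x)$ with that mark. Within each $Q\subset\cD(x)$ such points have volume at most $(1+\Lambda^{-1/4})\,|Q|\,\beta_{\cD(x)}(\mk)$. Since $k_{B^-(x),B'}$ has integral one, the result is at most $(1+o(1))|M|^{-1}\beta_{\cD(x)}(\mk)$.

Thus the law of $(x,\mk(y))$, restricted to $\cE$, is at most $1+o(1)$ times the probability measure $\mu(dx)\,\beta_{\cD(x)}(\mk)$. As it has mass $1-o(1)$, the two are at distance $o(1)$ in total variation. In particular, for \emph{every} bounded $f$,
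\[
\bE\big[\Id_\cE\,f(x)\,g(y)\big]=\int f\,u\,d\mu+o(1)\|f\|_\infty .
\]

It remains to replace $x$ and $y$ by $z$. By Lemma \ref{lem:slide}(a), $g(y)-g(z)=o(1)$, and $f(x)-f(z)=o(1)$ if $f$ is a past observable. If $f=u\circ\Phi^{-t}$, then $|\Phi^{-t}x-\Phi^{-t}z|\leq h\delta$. The point $\Phi^{-t}z$ is distributed according to $\mu$, so the two lie in the same cube with probability $1-o(1)$. In both cases the left hand side above is $\int fg\,d\mu+o(1)$.
\end{proof}

\section{Almost invariant functions}\label{sec:hopf}
This section concerns only the uncoupled flow. Mixing of the single discs would not be enough, since the functions to be treated become rougher as $\ve\to0$. What is needed is that the flow is contact.

\begin{lem}\label{lem:hopf}
Let $u=u_\ve$ be uniformly bounded functions on $M_0$, constant on the cubes of side $\delta=\delta(\ve)\to0$. Suppose that $\|u\circ\Phi_0^L-u\|_{L^1(\mu_0)}\to0$, where $L/\ln\delta^{-1}\to\infty$. Then $\|u-\mu_0(u\,|\,E)\|_{L^1(\mu_0)}\to0$.
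\end{lem}
\begin{proof}
Write $x=(y,\zeta)$. Here $y\in D_1\times S^1$ gives the position and direction of the first disc, and $\zeta$ collects all the other variables, including all the speeds. Then $\mu_0=m\times\mu'$, with $m$ the Liouville measure of the unit speed flow $\phi^t$ in $D_1$. It suffices to show that $u-\int u\,dm\to0$ in measure. Indeed, the same then holds for each disc, and $\mu_0(\cdot\,|\,E)$ is the composition of these $N$ averages.

Take the product set $\{[a,b]\}$, the measures $\alpha,\beta$ and the functions $\ell^s,\ell^u$ of (P2) in Appendix \ref{sec:planar}. Put
\[
U(a,b,t,\zeta)=u(\phi^t[a,b],\zeta),\qquad t\in\bR .
\]
Give the variables of type $a,b,t,\zeta$ the independent laws $\alpha$, $\beta$, $\frac12e^{-|t|}dt$, $\mu'$. Write $\approx$ between two functions whose difference tends to zero in probability. This relation is preserved by shifts of $t$ that depend measurably on the other variables, but not on $\ve$. By ergodicity the law of $\phi^t[a,b]$ is equivalent to $m$. So it suffices to prove that $U\approx c(\zeta)$, for some $c=c_\ve$. From now on I omit $\zeta$ from the notation.

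Consider the two points
\[
x=(\phi^{t+\ell^s(a,b)}[a,b],\zeta),\qquad x'=(\phi^{t+\ell^s(a,b')}[a,b'],\zeta).
\]
Their laws are absolutely continuous and independent of $\ve$. Hence $u(x)\approx u(\Phi_0^Lx)$ and $u(x')\approx u(\Phi_0^Lx')$. With probability $1-o(1)$, the point $\Phi_0^Lx$ is at distance at least $\delta^2$ from the boundary of its cube, and its first disc is at distance at least $\delta^2$ from the walls. By (P2), the positions along the two orbits converge to each other exponentially. When the orbits are that far from the walls, so do the velocities, up to a factor $\delta^{-2}$. Since $L/\ln\delta^{-1}\to\infty$, the points $\Phi_0^Lx$ and $\Phi_0^Lx'$ lie in the same cube with probability $1-o(1)$. Thus $u(x)\approx u(x')$.

Average over $b'$, and argue in the same way for the unstable curves, using $\Phi_0^{-L}$. We obtain bounded functions $H^s,H^u$, depending on $\ve$, with
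\[
U(a,b,t+\ell^s(a,b))\approx H^s(a,t),\qquad U(a,b,t+\ell^u(a,b))\approx H^u(b,t).
\]
Let $\ell=\ell^s-\ell^u$. Then
\begin{equation}\label{eq:su}
H^s(a,t)\approx H^u(b,t+\ell(a,b)).
\end{equation}
Using this at the four corners of a rectangle yields $H^u(b,t)\approx H^u(b,t+\Ar)$, where
\[
\Ar(a,a',b,b')=\ell(a,b')-\ell(a,b)-\ell(a',b')+\ell(a',b).
\]

By (P2), $\Ar$ is the signed area of the quadrilateral bounded by $a,a',b,b'$. For almost every $(b,b')$ the set $I$ of the curves between $b$ and $b'$ has $\beta(I)>0$. Fix such a pair, and fix $a'$. Then $a\mapsto\Ar$ is monotone. Its increment over an interval of curves $I'$ is at least the area of the set $\{[a,b'']: a\in I',\ b''\in I\}$. That area defines a measure in $I'$ equivalent to $\alpha$. Hence $a\mapsto\Ar$ sends each set of full $\alpha$-measure to a set of positive outer Lebesgue measure.

Given any sequence $\ve\to0$, pass to a subsequence along which, for almost every $(a,a',b,b',\zeta)$,
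\[
H^u(b,\cdot+s)-H^u(b,\cdot)\to0\ \text{ in }L^1_{\rm loc}(\bR)\qquad\text{for }s=\Ar(a,a',b,b').
\]
For given $(b,\zeta)$, the $s$ with this property form a measurable subgroup of $\bR$. For almost every $(b,\zeta)$ we have just seen that it has positive measure, so it is all of $\bR$. By dominated convergence $H^u(b,t)\approx c(b):=\int_0^1H^u(b,s)\,ds$. Now \eqref{eq:su} gives $H^s(a,t)\approx c(b)$, whence $c(b)\approx c(b')$. Therefore $U\approx\int c(b)\,d\beta$, as required.
\end{proof}

\section{Collisions do not cluster}\label{sec:cluster}
The last task is to rule out quick returns. The useful observation is that changing the speed of a disc does not change its path. So the speeds decide whether two discs reach the same place at the same time.

\begin{lem}\label{lem:cluster}
$\displaystyle\lim_{\Delta\to0}\ \limsup_{\ve\to0}\ \ve^{-\gamma}\nu(\tau\leq\Delta\ve^{-\gamma})=0$.
\end{lem}
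\begin{proof}
Fix a pair of neighbours, say $1\sim2$, and a small $\eta>0$. Let $t=\Delta\ve^{-\gamma}$ and $w_i=|v_i|$. Regard $\nu$ as a measure on the states just after a collision between $1$ and $2$. Discard the states in which one of the following occurs:
\begin{itemize}
\item some speed is less than $\eta$;
\item another pair satisfies $|q_i-q_j|\leq\sigma+2\ve$;
\item the discs are small and $q_1$ is within $\eta$ of a wall.
\end{itemize}
These states have measure at most $C(\eta+\ve^2)\ve^\gamma$.

From any remaining state, $|q_1-q_2|$ increases under the uncoupled flow for a time $2c_\eta$ independent of $\ve$. For small discs this is clear. For caged discs, {\bf 3} implies that near $c_{12}$ the inward normals to the walls have positive scalar product with $q_1-q_2$, and symmetrically near $c_{21}$. Hence $|q_1-q_2|^2$ is a convex function of time as long as both discs stay in fixed neighbourhoods of these corners.

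In particular, $\tau>\ve$ for the remaining states. Let $\Gamma$ be the set of those with $\tau\leq t$. The flow box $\bigcup_{0<s<\ve}\Phi^s\Gamma$ has $\mu$-measure $\ve\,\nu(\Gamma)$, and it is contained in $S\cap\cR$, where the two sets are defined as follows.
\begin{itemize}
\item On $S$ all the speeds are in $[\eta,1]$. For caged discs, $q_1$ and $q_2$ are within $C_1\ve$ of $c_{12}$ and $c_{21}$. For small discs, $|q_1-q_2|\leq3\ve$ and $q_1$ is at least $\eta/2$ away from the walls.
\item On $\cR$ there is an \emph{encounter}, that is $|q_i-q_j|\leq\sigma$, under the uncoupled flow. It occurs either at a time in $[c_\eta,t]$ for the pair $\{1,2\}$, or at a time in $[0,t]$ for another pair.
\end{itemize}
Let $\bP$ be the probability under which the positions are uniform subject to the constraints in $S$, the directions are uniform, the speeds are uniform in $[\eta,1]$, and these three groups are independent. On $S$ we have $\mu\leq C\ve^{\gamma+1}\bP$. I will show that
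\begin{equation}\label{eq:return}
\bP(\cR)\leq C_\eta\ve^\gamma t+o(1).
\end{equation}
Summing over the pairs, this gives $\omega(\Delta)\leq C\eta+C_\eta\Delta$, which proves the Lemma.

\smallskip\noindent\emph{Caged discs.}
Under $\bP$ the discs are independent. The corners have angles less than $\pi$. So there is $C_2$ such that a disc lying within $C_1\ve$ of a corner has, at most a path length $C_2\ve$ earlier or later, a collision within $C_2\ve$ of that corner. Let $\mathcal U$ be the set of such collisions, in the collision space of $D_i$. It has measure $\cO(\ve)$. Applying (P1) to a Lipschitz majorant of $\Id_{\mathcal U}$,
\[
m_c(\mathcal U\cap T^{-k}\mathcal U)\leq C\min\{\ve,\ \ve^2+\ve^{-2}\vartheta^{|k|}\}.
\]
Let $\Sigma_i\subset\bR$ be the set of the arc lengths at which the path of the $i$-th disc has a collision in $\mathcal U$. Let $N_i(s)=\#(\Sigma_i\cap[-1,s])$. These quantities do not depend on the speeds. I claim that, for all $i$ and $s\geq0$,
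\begin{equation}\label{eq:visits}
\bE\, N_i(s)\leq C(\Lambda+\ve s).
\end{equation}
For $i>2$ this follows from stationarity. For $i=1,2$ the initial state is uniform on a set of measure of order $\ve^2$, contained in a flow box of height $2C_2\ve$ over $\mathcal U$. Hence
\[
\bE\, N_i(s)\leq C\ve^{-1}\sum_{|k|\leq C(1+s)}m_c(\mathcal U\cap T^{-k}\mathcal U),
\]
which gives \eqref{eq:visits}.

Suppose that there is an encounter between $i$ and $j$, with $j>2$. Then, for some $s\in\Sigma_i\cap[-1,t+1]$, the disc $j$ is within $C_\eta\ve$ of a corner at the time $s/w_i$. The disc $j$ is stationary and independent of $i$. So this has probability at most
\[
C_\eta\ve^2\,\bE\, N_i(t+1)\leq C_\eta\ve^3t+o(1).
\]

Suppose instead that $1$ and $2$ meet at a time in $[c_\eta,t]$. Then there are $s\in\Sigma_1$ and $s'\in\Sigma_2$ with
\[
\eta c_\eta/2\leq s\leq t+1,\qquad 0\leq s'\leq C_\eta s,\qquad|s/w_1-s'/w_2|\leq C_\eta\ve .
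\]
Given the paths and $w_2$, each pair $(s,s')$ confines $w_1$ to a set of measure at most $C_\eta\ve/s$. Group the values of $s$ dyadically and use independence and \eqref{eq:visits}. The probability is at most
\[
C_\eta\sum_{\eta c_\eta/4\leq2^l\leq t+1}\frac{\ve}{2^l}\,(\Lambda+\ve2^l)^2\leq C_\eta\ve^3t+o(1).
\]
This proves \eqref{eq:return} for caged discs.

\smallskip\noindent\emph{Small discs.}
An encounter implies that $|q_i-q_j|\leq3\ve$ at a nearby multiple of $\ve$. At a given time this has probability at most $C\ve^2$ if $j>2$, by stationarity and independence. The same bound holds for the pair $\{1,2\}$ at the times larger than $\Lambda^2$. To see it, condition on the second disc and on $w_1$. The first disc must then go from a given ball of radius $3\ve$ to another one. By (P3), applied to two bump functions, this has probability at most $C\ve^{-2}(\ve^4+\ve^{-4}e^{-c\eta\Lambda^2})$. Summing over the times, these cases contribute at most $C\ve t+o(1)$.

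It remains to consider an encounter between $1$ and $2$ at a time in $[c_\eta,2\Lambda^2]$. Only $C\Lambda^2$ free flights of each path are involved. Condition on $q_1$ and on the second path, and apply (P4). Except with probability $C_\eta\Lambda^4\ve^{1/4}$, the lines carrying any flight of the first path and any flight of the second make an angle at least $\ve^{1/2}$.

When this is so, an encounter must take place within $C\ve^{1/2}$ of one of the at most $C\Lambda^4$ crossings of these lines near the flights. Let $s,s'$ be the arc lengths corresponding to the crossing. Then $s\geq\eta c_\eta/2$ and $|s/w_1-s'/w_2|\leq C_\eta\ve^{1/2}$. Given the paths and $w_2$, this confines $w_1$ to a set of measure at most $C_\eta\ve^{1/2}$. The total probability is $o(1)$, and \eqref{eq:return} follows.
\end{proof}

\appendix
\section{Planar dispersing billiards}\label{sec:planar}
Here are the facts about one particle that were used above. Let $D$ be a table as in {\bf 1} or {\bf 4}. Let $\phi^t$ be its unit speed flow, with Liouville probability $m$. Let $T$ be its collision map, with the invariant probability $m_c$ proportional to the area form $\cos\vf\,dr\,d\vf$.

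Property (P1) and the product set in (P2) are due to Young \cite{Y} for tables as in {\bf 4}. For tables with corners they were proved by Chernov \cite{Ch} under a complexity assumption, which De Simoi and T\'oth \cite{DT} showed to be unnecessary. For the bound on the number of collisions see \cite[Section 2.4]{CM}.

\medskip\noindent{\bf (P1)} A path of length $s$ has at most $C(1+s)$ collisions. There is $\vartheta<1$ such that, for Lipschitz functions $f,g$ on the collision space,
\[
|m_c(f\cdot g\circ T^k)-m_c(f)\,m_c(g)|\leq C\vartheta^{k}\|f\|_{\rm Lip}\|g\|_{\rm Lip}.
\]
In particular, $T$ and $\phi^t$ are ergodic.

\medskip\noindent{\bf (P2)} In a small disc of the collision space there are a family $\{a\}$ of disjoint local stable curves and a family $\{b\}$ of disjoint local unstable curves, such that each $a$ crosses each $b$ at exactly one point $[a,b]$. The set of these points has positive measure. On it, $m_c$ is equivalent to a product of probabilities $\alpha(da)\beta(db)$. The maps $T^k$, $k\geq0$, are smooth on the stable curves and contract them exponentially. The same is true of $T^{-k}$ on the unstable curves.

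Moreover, there are functions $\ell^s,\ell^u$ with the following properties.
\begin{itemize}
\item For fixed $a$, the positions of the points $\phi^{t+\ell^s(a,b)}[a,b]$ approach each other exponentially as $t\to+\infty$.
\item For fixed $b$, the same holds for $\phi^{t+\ell^u(a,b)}[a,b]$ as $t\to-\infty$.
\item The alternating sum of $\ell^s-\ell^u$ over the corners of the quadrilateral bounded by $a,a',b,b'$ is its signed area.
\end{itemize}
This last part is the usual computation of the temporal distance, see \cite{KB} and \cite[Section 6.11]{CM}. Briefly, the differential of the free path is $T^*\lambda-\lambda$, where $\lambda=\pm\sin\vf\,dr$. So one can take for $\ell^s$ and $\ell^u$ primitives of $-\lambda$ along the stable and the unstable curves. The alternating sum is then the integral of $\pm\lambda$ around the quadrilateral, and Stokes' Theorem applies.

\medskip\noindent{\bf (P3)} Assume {\bf 4}. By \cite{BDL}, if $f,g$ are $\cC^2$ functions of the position, then
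\[
|m(f\cdot g\circ\phi^t)-m(f)\,m(g)|\leq Ce^{-ct}\|f\|_{\cC^2}\|g\|_{\cC^2}.
\]

\medskip\noindent{\bf (P4)} Assume {\bf 4}. Start from a given point, at least $\eta/2$ away from the walls, in a uniformly distributed direction. Then, for each $k\geq0$ and each arc $I\subset S^1$, the direction of the $k$-th free flight belongs to $I$ with probability at most $C_\eta|I|^{1/2}$.

This is obvious for $k=0$. For $k\geq1$ it follows from the growth lemma for one particle \cite[Chapters 5 and 7]{CM}. Indeed, the first collision is distributed on a bounded number of unstable curves, with slope and curvature at most $C_\eta$. Its density is a smooth positive multiple of $\cos\vf$. The growth lemma and the distortion bounds then show that the law of each collision is a mixture of measures on unstable curves, with densities comparable to the uniform one. The curves shorter than $l$ have total weight at most $C_\eta l$. Along an unstable curve the outgoing direction turns monotonically, at a rate bounded above and below. Hence the probability in question is at most $C_\eta(l+|I|/l)$, and one takes $l=|I|^{1/2}$.

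\end{document}
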